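\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\renewcommand{\epsilon}{\varepsilon}
\def\R{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\cd}{\nabla}
\newcommand{\inner}[2]{\left\langle#1,#2\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Multiplicity one for free boundary MCF]{Multiplicity one for free boundary mean curvature flow of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every tangent flow at the first singular time of an embedded free boundary mean curvature flow in a convex domain of $\R^3$ is a smooth self-shrinker of multiplicity one. We also prove that, if the barrier is positively curved, then a flow which exists for all time subconverges smoothly, with multiplicity one, to an embedded free boundary minimal surface. No curvature condition is imposed on the evolving surface.
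\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A surface moves by \emph{free boundary mean curvature flow} in a domain $\Omega$ if its velocity is its mean curvature vector and it meets the \emph{barrier} $\pd\Omega$ orthogonally along its boundary. Magnifying the flow about a singular point produces an ancient solution, called a \emph{tangent flow}, which is self-similar by the monotonicity formula \cite{Hu,Buckland,Edelen}. The tangent flow describes the singularity faithfully only if it has multiplicity one, for only then does the local regularity theory apply.

For closed embedded surfaces in $\R^3$, Ilmanen \cite{Ilmanen} proved that tangent flows at the first singular time have smooth support, and conjectured that their multiplicity is one. Li and Wang \cite{LiWang} confirmed this under a bound on the mean curvature. The conjecture was settled by Bamler and Kleiner \cite{BK}.

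In the presence of a barrier, the singularities are understood for curves \cite{LZ}, and for hypersurfaces satisfying a curvature condition. Convex hypersurfaces in a ball shrink to round half-points \cite{Stahl}, as do sufficiently convex surfaces in a convex domain \cite{HirschLi}, and there is a structure theory for mean convex flows \cite{EHIZ}. Bao and Haslhofer \cite{BH} have recently studied the flow through cylindrical singularities. On the side of the models, Bourni and Langford \cite{BL} classified the convex ancient solutions in the ball, and Bourni and Franz \cite{BF} studied ancient solutions emerging from free boundary minimal hypersurfaces. For a general embedded surface, however, several sheets might merge at a boundary point, or a sheet might collapse onto the barrier. To our knowledge, neither possibility has been excluded.

We exclude both. Throughout, $\Omega\subset\R^3$ is a bounded convex domain with smooth boundary, and $\{M_t\}_{t\in[0,T)}$ is a smooth free boundary mean curvature flow of compact, properly embedded surfaces in $\overline\Omega$.

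\begin{theorem}\label{thm:finite}
Suppose that $T<\infty$ and let $Y\in\overline\Omega$. Every sequence $\lambda_j\searrow0$ has a subsequence along which
\[
\lambda_j^{-1}\big(M_{T+\lambda_j^2t}-Y\big)\to\sqrt{-t}\,\Sigma\,,\quad t<0\,,
\]
locally smoothly and with multiplicity one. Here $\Sigma$ is a smooth, properly embedded (possibly empty) self-shrinker. It lies in $\R^3$ if $Y\in\Omega$. If $Y\in\pd\Omega$, it lies in the tangent halfspace of $\Omega$ and meets the boundary plane orthogonally.
\end{theorem}

The same method rules out singularities at infinite time. (In other settings, Chen and Sun \cite{ChenSun} have constructed flows which converge with multiplicity two as $t\to\infty$.)

\begin{theorem}\label{thm:infinite}
Suppose that $T=\infty$ and that $\pd\Omega$ has positive curvature. Every sequence $t_j\to\infty$ has a subsequence along which $M_{t_j}$ converges smoothly, with multiplicity one, to a properly embedded free boundary minimal surface.
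\end{theorem}

The convex ancient solution of \cite{BL} begins at an equatorial disc and ends at a round half-point. For an arbitrary embedded disc in the ball, we find that the only other possible ending of the smooth flow is a neck-pinch.

\begin{corollary}\label{cor:discs}
If $M_0$ is a disc and $T<\infty$, then each tangent flow at a singular point is a shrinking round cylinder, a shrinking hemisphere, or half of a shrinking round cylinder (with axis in, or orthogonal to, the boundary plane). If $\Omega$ is the unit ball and $T=\infty$, then the limits in Theorem \ref{thm:infinite} are equatorial discs when $M_0$ is a disc, and critical catenoids when $M_0$ is an annulus.
\end{corollary}

Both theorems follow from Propositions \ref{prop:persistence}, \ref{prop:persistence long} and \ref{prop:everywhere} below. The boundary of $M_t$ may be empty, so we also obtain a short proof of the Bamler--Kleiner theorem for tangent flows at the first singular time. Their theorem covers general blow-up sequences and flows past singularities as well; we do not treat these here.

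The distance between neighbouring sheets is a supersolution to the heat equation, and so resists decay. The use of such a separation function together with Ilmanen's integral curvature bound is taken from \cite{BK}, and it has antecedents in \cite{LiWang} and in the compactness theorems \cite{CM,FL}. The difficulty is that sheets may be joined by tiny necks, whose motion is not controlled. Our main observation is a dichotomy (Proposition \ref{prop:dichotomy}): at its own scale, a neck either dissipates area or stays in place for a long time. Necks of the first kind are rare, by the monotonicity formula. Those of the second kind can be removed by logarithmic cut-off functions. An energy estimate then shows that a lower bound for the separation on most of the surface persists to all smaller scales. The convexity of $\Omega$ gives the boundary term for the separation a favourable sign.

\section{Preliminaries}

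We parametrize the flow by embeddings $X:M\times[0,T)\to\overline\Omega$ with $\pd_tX=H$, the mean curvature vector. The outward conormal of $M_t$ is the outward unit normal $N$ of $\Omega$, and $M_t\cap\pd\Omega=\pd M_t$. We write $\mu_t$ for the area measure, $A$ for the second fundamental form, $\cd$ and $D$ for the intrinsic and ambient gradients, and $\Box\doteqdot\pd_t-\Delta$.

A \emph{rescaling} is a flow obtained from the given one by a spacetime translation and a parabolic dilation by a factor $\lambda^{-1}\ge1$. Constants $C$ may depend on the given flow, but not on the rescaling.

\subsection{Limits}

The \emph{double} $\widetilde M_t$ is the union of $M_t$ with the image, under nearest point reflection across the barrier, of the part of $M_t$ in a fixed collar. It is an embedded $C^{1,1}$ surface, whose curvature at a reflected point is at most $C(|A|+\lambda)$. We likewise write $\tilde\mu$ for the sum of a limit measure $\mu$ and its reflection across the limiting barrier, with $\tilde\mu=\mu$ if the barriers escape to infinity.

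We use the following known facts. For the first three, see Edelen \cite{Edelen} and, away from the barrier, White \cite{White}.

\begin{enumerate}
\item[(A)] $\mu_t(B_s(Y))\le Cs^2$ for all $t$, $Y$ and $s$.
\item[(B)] Every sequence of rescalings subconverges to an integral free boundary Brakke flow, and their spacetime tracks accumulate only on its support. If the limit measures are continuous in time, then the convergence is locally uniform in time. Tangent flows are self-similar for $t<0$.
\item[(C)] Suppose that, at some point of such a limit, a tangent flow doubles to a static plane of multiplicity one. Then, near that point, the limit is a smooth, properly embedded free boundary flow, and the convergence is smooth with multiplicity one. Similarly, the given flow has bounded curvature near $(Y,T)$ if it has such a tangent flow, or an empty one, at $(Y,T)$.
\item[(D)] Let $\Sigma_j$ be properly embedded $C^{1,1}$ surfaces without boundary in an open set $U\subset\R^3$, with uniformly bounded area ratios. If $\int|A|^2\to0$ on compact subsets of $U$, then every limit of their area measures is a properly embedded, totally geodesic surface in $U$ with locally constant integer multiplicity.
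\end{enumerate}

Fact (D) follows from Simon's decomposition lemma \cite[Lemma 2.1]{Simon}, as in \cite{Ilmanen}. Indeed, $\Sigma_j$ is locally a union of boundedly many graphs of small slope, apart from sets of small total diameter. Two limiting planes cannot cross, since the corresponding graphs would intersect.

Finally, extend $N$ to a smooth vector field of length at most one. Applying the divergence theorem to $fN$ yields, for Lipschitz $f\ge0$,
\begin{equation}\label{eq:trace}
\int_{\pd M_t}f\le\int_{M_t}\big(|\cd f|+|H|f+Cf\big)\,.
\end{equation}

\subsection{The weighted area}

Given a \emph{centre} $(Y,t_0)$, with $Y$ in the closed domain, set $\tau\doteqdot t_0-t$ and
\[
\rho\doteqdot\frac{\mathrm e^{-|X-Y|^2/4\tau}}{4\pi\tau}\,,\qquad \gamma_t\doteqdot\rho\mu_t\,,\qquad S\doteqdot H+\frac{(X-Y)^\perp}{2\tau}\,.
\]
Huisken's computation \cite{Hu} gives, for Lipschitz functions $U$ on spacetime and almost every $t$,
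\begin{equation}\label{eq:Huisken}
\frac{d}{dt}\int U\,d\gamma_t=\int\big(\rho\,\pd_tU+\cd U\cdot\cd\rho\big)\,d\mu_t-\int U|S|^2d\gamma_t-\int_{\pd M_t}U\,\pd_N\rho\,.
\end{equation}
By convexity, $-\pd_N\rho=\frac{\inner{X-Y}{N}}{2\tau}\rho\ge0$. We define
\[
\beta(t)\doteqdot-\int_{\pd M_t}\pd_N\rho\quad\text{and}\quad\mathcal D(t_1,t_2)\doteqdot\int_{t_1}^{t_2}\left(\int|S|^2d\gamma_t+\beta(t)\right)dt\,.
\]
The \emph{dissipation} $\mathcal D$ is scale invariant. Note that \eqref{eq:Huisken} also holds in the \emph{unweighted case}, $\rho\equiv1$, $S=H$, $\beta=0$.

\begin{lemma}\label{lem:dissipation}
Suppose that $\inner{X-Y}{N}\le\Lambda|X-Y|^2$ on the barrier. If $t_0-1\le t_1<t_2<t_0$, then
\[
\mathcal D(t_1,t_2)\le3\big(\gamma_{t_1}(\R^3)-\gamma_{t_2}(\R^3)\big)+C_\Lambda\sqrt{t_0-t_1}\,.
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:trace} to $f=|X-Y|^2\rho/\tau$. Estimating $|H|\le|S|+|X-Y|/2\tau$ and using (A) and Young's inequality, we obtain
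\[
\beta\le\tfrac12\int|S|^2d\gamma_t+C_\Lambda\tau^{-1/2}\,.
\]
Now use \eqref{eq:Huisken} with $U=1$ and integrate.
\end{proof}

The hypothesis holds with $\Lambda=C$ if $Y$ lies on the barrier, and otherwise with $\Lambda$ the reciprocal of the distance from $Y$ to the barrier. In particular, $\gamma_t(\R^3)$ converges and $\mathcal D(t,t_0)\to0$ as $t\to t_0$.

We shall also need a Poincar\'e inequality for functions of small support (cf. \cite{Ecker}).

\begin{lemma}\label{lem:Poincare}
There exists $a_1\in(0,1)$ with the following property. If $\tau\le1$ and $v\ge0$ is a Lipschitz function on $M_t$ with $\gamma_t(\{v>0\})\le a_1$, then
\[
\int v^2d\gamma_t\le\tau\int\big(|\cd v|^2+v^2|S|^2\big)\,d\gamma_t\,.
\]
The same holds in the unweighted case, with $\tau$ replaced by $1$.
\end{lemma}
\begin{proof}
We may assume that $Y=0$ and $\tau=1$. Write the inequality as $m\le Q$. The divergence theorem, applied to $v^2\rho X$, gives
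\[
\tfrac12\int v^2|X|^2d\gamma_t=\int\big(2v^2+2v\inner{\cd v}{X}+v^2\inner{S}{X}\big)d\gamma_t-\int_{\pd M_t}v^2\rho\inner{X}{N}.
\]
Since $\inner{X}{N}\ge0$, it follows that $\int v^2|X|^2d\gamma_t\le C(m+Q)$. The Michael--Simon inequality \cite{MS}, with its boundary term estimated by \eqref{eq:trace}, then gives for $f\doteqdot v^2\rho$
\[
\left(\int f^2d\mu_t\right)^{1/2}\le C\int\big(|\cd f|+|H|f+f\big)d\mu_t\le C(m+Q)\,.
\]
The set $\{v>0\}\cap B_R$ has area at most $4\pi\mathrm e^{R^2/4}a_1$. Estimating separately inside and outside $B_R$,
\[
m\le C(m+Q)\big(\mathrm e^{R^2/8}a_1^{1/2}+R^{-2}\big)\,.
\]
Choose $R$ large and then $a_1$ small. In the unweighted case, the same argument gives $m\le C(m+Q)a_1^{1/2}$ directly.
\end{proof}

\subsection{The total curvature}

Ilmanen's local Gauss--Bonnet estimate \cite{Ilmanen} extends to free boundaries.

\begin{lemma}\label{lem:GB}
For any concentric balls $B_R\subset B_{3R}$ and any $t$,
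\[
\int_{B_R}|A|^2d\mu_t\le C+C\int_{B_{3R}}|H|^2d\mu_t\,.
\]
\end{lemma}
\begin{proof}
By scale invariance, we may consider the given flow, and we may assume that $R\le\diam\Omega$. Put the centre of the balls at the origin. By \eqref{eq:trace} and (A), the length $\ell$ of $\pd M_t\cap B_{2R}$ is at most $CR\big(1+\int_{B_{3R}}|H|^2\big)$.

For almost every $s\in(R,2R)$, the surface $M_t\cap\overline B_s$ has piecewise smooth boundary, with $n(s)\doteqdot\#(\pd M_t\cap\pd B_s)$ corners. The curvature $k$ of the space curve $M_t\cap\pd B_s$ satisfies $k\le(|A|+s^{-1})/|\cd|X||$. By Fenchel's theorem, this curve has at most $\frac1{2\pi}\int k$ closed components. So $M_t\cap\overline B_s$ has at most $C+n(s)+\frac1{2\pi}\int k$ boundary components, and its genus is at most that of $M$. The geodesic curvature of $\pd M_t$ is a normal curvature of the barrier, and so is bounded. The Gauss equation and the Gauss--Bonnet theorem therefore give
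\[
\int_{B_s}\big(|A|^2-|H|^2\big)d\mu_t\le C\left(1+\ell+n(s)+\int_{M_t\cap\pd B_s}k\right).
\]
Let $\varphi(s)$ decrease linearly from $1$ at $s=R$ to $0$ at $s=2R$, and extend it by constants. Multiply by $-(\varphi^2)'$ and integrate in $s$. By the coarea formula,
\[
\int\varphi^2\big(|A|^2-|H|^2\big)d\mu_t\le C+\frac{C\ell}{R}+\frac CR\int\varphi\big(|A|+R^{-1}\big)d\mu_t\,.
\]
The claim follows from Young's inequality and (A).
\end{proof}

\section{The separation}

\subsection{Layered points}

Fix $s_*>0$, small compared with the width of the collar. For $z=(p,t)\in M\times(0,T)$, the \emph{density scale} is
\[
r(z)\doteqdot\min\Big(\{s_*\}\cup\big\{s>0:\big|\widetilde M_t\cap\overline B_s(X(z))\big|\ge\tfrac32\pi s^2\big\}\Big)\,.
\]
Since $\widetilde M_t$ is a smoothly varying embedded $C^1$ surface, $r$ has a positive lower bound on compact time intervals. Since the area in a closed ball is upper semicontinuous, $r$ is lower semicontinuous.

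A \emph{chord} at $z$ is a nontrivial segment from $X(z)$ to a point of $M_t$ (respectively $\pd\Omega$) which is normal to $M_t$ (respectively $\pd\Omega$) at that point, and which makes an angle of at most $\frac\pi4$ with the normal line of $M_t$ at $X(z)$. The \emph{separation} $d(z)$ is the infimum of the lengths of the chords at $z$.

We call $z$ \emph{layered} if it has a neighbourhood in $M\times(0,T)$ on which the following hold.
\begin{enumerate}
\item[(L1)] $\frac14r\le d\le2r$.
\item[(L2)] $d$ is Lipschitz and semiconcave, and $\Box\log d\ge\frac34|\cd\log d|^2$ almost everywhere.
\item[(L3)] At points of $\pd M$, every limit of values of $\cd d$ is the tangential part of $(X-Y)/d$ for some $Y\in\overline\Omega$ with $|X-Y|=d$.
\end{enumerate}
The layered points form an open set $G$. On a rescaling, we use the same set $G$ and the rescaled functions $r$ and $d$.

Given $\epsilon\in(0,1)$ and $K\ge\epsilon^{-1}$, we associate to $z=(p,t)$, with $r=r(z)$, the interval $I_z\doteqdot(t-K^2r^2,t+K^2r^2)$ and the cylinders
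\[
P(z)\doteqdot B_{Kr}(X(z))\times I_z\quad\text{and}\quad Q(z)\doteqdot B_{r/\epsilon}(X(z))\times I_z\,.
\]
It is essential in the next proposition that $\epsilon$ does not depend on $K$.

\begin{proposition}\label{prop:dichotomy}
There exists $\epsilon\in(0,1)$ such that, for each $K\ge\epsilon^{-1}$, there exists $\eta>0$ with the following property. If $z\notin G$, $r=r(z)\le\eta$ and $I_z\subset(0,T)$, then either
\[
\text{\rm(a)}\;\;\iint_{P(z)}|H|^2d\mu_t\,dt>\eta r^2\quad\text{or}\quad\text{\rm(b)}\;\;\iint_{Q(z)}|A|^2d\mu_t\,dt\ge\epsilon K^2r^2\,.
\]
\end{proposition}
\begin{proof}
Suppose not. Then, for each $j\ge2$, there are $K_j\ge j$ and $z_j\notin G$ which violate the claim with $\epsilon=1/j$, $K=K_j$ and $\eta=\eta_j\doteqdot(jK_j)^{-2}$. Rescale so that $z_j$ is at the spacetime origin and $r(z_j)=1$. After passing to a subsequence, the barriers converge to a plane $\Pi$ or escape to infinity. We will show that $z_j$ is layered for large $j$.

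\emph{Step 1: the limit.} Since (b) fails, there is a time $t_j\in(-K_j^2,K_j^2)$ at which $\int_{B_j}|A|^2\le1/j$. For $\varphi\in C^1_c(\R^3)$,
\[
\frac d{dt}\int\varphi\,d\mu^j_t=\int\big(\inner{D\varphi}{H}-\varphi|H|^2\big)d\mu_t^j\,.
\]
Since (a) fails, the total variation of $\int\varphi\,d\mu^j_t$ over $(-K_j^2,K_j^2)$ is at most $C_\varphi(\eta_j+K_j\sqrt{\eta_j})$, which tends to zero. So the flows subconverge to a static measure $\mu$, which is also the limit of $\mu^j_{t_j}$. By (A) and (D), $\tilde\mu$ is a finite sum of parallel planes with integer multiplicities. If $\Pi$ exists, then by symmetry these planes are parallel or orthogonal to $\Pi$. The multiplicity of $\Pi$ itself is even, since $\mu$ is integral.

By (B), one of the planes, $E$, contains the origin. The definition of $r$ implies that
\[
\tilde\mu(B_s)\le\tfrac32\pi s^2\;\;\text{for}\;\;s\le1\quad\text{and}\quad\tilde\mu(\overline B_1)\ge\tfrac32\pi\,.
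\]
So $E$ has multiplicity one, and in particular $E\ne\Pi$. Moreover, the distance $h$ from $E$ to the nearest other plane satisfies $1/\sqrt2\le h<1$.

By (B) and (C), for large $j$ and $|t|\le1$, the surface $M^j_t\cap B_{10}$ splits into two disjoint parts. One is a sheet $W_t$ which converges smoothly to the part of $E$ in the limiting domain. The other, $W_t'$, converges in the Hausdorff sense to the corresponding part of the other planes. From now on we consider points $X=X(p,t)\in W_t\cap B_1$, with $|t|<1$ and $j$ large. The area ratio of $\widetilde M^j_t$ about $X$ is close to one at radii up to $0.7$, and exceeds $\frac32$ at radius $1.1$. Thus $0.7\le r\le1.1$.

\emph{Step 2: the separation is a distance.} Let $\Gamma_t$ be the union of $W'_t$ and the barrier if $\Pi$ exists and is parallel to $E$. Otherwise let $\Gamma_t\doteqdot W_t'$. Then $\dist(X,\Gamma_t)$ converges uniformly to a number in $[h/2,h]$, and the directions of the minimizing segments converge uniformly to the normal direction of $E$.

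Each minimizing segment $XY$ is a chord. This is clear unless $Y\in\pd M^j_t$. In that case, $\inner{Y-X}{N(Y)}$ is nonpositive by minimality and nonnegative by convexity, so the segment is again normal to $M^j_t$ at $Y$. Conversely, every chord of length at most $2$ ends on $\Gamma_t$. Indeed, segments ending on $W_t$ are almost parallel to $E$, and so are segments normal to the barrier when $\Pi\perp E$. We conclude that
\[
d=\dist(X,\Gamma_t)\,.
\]
This gives (L1). For fixed $j$, it also expresses $d$ locally as the minimum of a compact family of smooth functions of $(p,t)$. So $d$ is Lipschitz and semiconcave. Wherever it is differentiable, $\cd d=e^\top$, where $e\doteqdot(X-Y)/d$ and $Y$ is any nearest point. This gives (L3), and shows that $|\cd d|\le\frac12$.

\emph{Step 3: the differential inequality.} By Alexandrov's theorem, it suffices to consider an interior point $(p,t)$ at which $d$ is twice differentiable. Suppose first that a nearest point $Y$ belongs to $W_t'$, say $Y=X(q,t)$. The function
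\[
(p',q',t')\mapsto|X(p',t')-X(q',t')|-d(p',t')
\]
has a local minimum at $(p,q,t)$. Hence $\pd_td=\inner{e}{H_p-H_q}$. The tangent plane at $q$ is $e^\perp$, and it makes an angle $\theta$ with the tangent plane at $p$, where $\sin\theta=|\cd d|$. Choose orthonormal bases $\{e_1,e_2\}$ at $p$ and $\{f_1,f_2\}$ at $q$ with $e_2=f_2$ and $\inner{e_1}{f_1}=\cos\theta$. Sum the second variations in the directions $(e_i,f_i)$. (If $q\in\pd M$, reverse a direction if necessary, so that $f_i$ does not point out of $M$.) We obtain
\begin{align*}
\Delta d&\le\inner{e}{H_p-H_q}+\frac{|e_1-f_1|^2-\inner{e_1}{e}^2}{d}\\
&=\pd_td+\frac{(1-\cos\theta)^2}{d}\le\pd_td+\frac{|\cd d|^4}{d}\,.
\end{align*}
If instead $Y$ is a point of the barrier, then by convexity $d$ is touched from above by $\inner{Y-X}{N(Y)}$. This function solves the heat equation, so $\Box d\ge0$.

In either case $\Box d\ge-|\cd d|^2/4d$, which is (L2). So $z_j\in G$, a contradiction.
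\end{proof}

\subsection{A subsolution}

We consider two kinds of threshold function $\sigma$. The first is a positive constant. The second is used only when $\pd\Omega$ has positive curvature. In that case, there is $c_0>0$ such that
\[
\inner{X-Y}{N(X)}\ge c_0|X-Y|^2\quad\text{for all}\;\;X\in\pd\Omega,\;Y\in\overline\Omega\,.
\]
We arrange that $0\in\Omega\subset B_{R_0}$, fix $\alpha>0$ with $2\alpha R_0\le c_0$ and $8\alpha R_0^2\le1$, and let $\sigma$ be a positive multiple of $\mathrm e^{\alpha(|X|^2+t)}$.

In both cases, define the closed set $Z\doteqdot\{r\le\sigma\}\setminus G$ and the function
\[
u\doteqdot\big(1-2\sqrt{d/\sigma}\big)_+\;\;\text{on}\;\;G\,,\qquad u\doteqdot0\;\;\text{elsewhere}.
\]
By (L1),
\begin{equation}\label{eq:u values}
u=0\;\;\text{on}\;\;\{r\ge\sigma\}\quad\text{and}\quad u\ge\tfrac34\;\;\text{on}\;\;G\cap\{r\le\sigma/128\}\,.
\end{equation}

\begin{lemma}\label{lem:subsolution}
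The function $u$ is locally Lipschitz away from $Z$. For almost every $t$ and every Lipschitz function $\zeta\ge0$ on $M$ supported away from $Z$ (but not necessarily away from $\pd M$),
\[
\int\big(\zeta\,\pd_tu+\cd\zeta\cdot\cd u\big)d\mu_t\le-\tfrac13\int\zeta|\cd u|^2d\mu_t\,.
\]
\end{lemma}
\begin{proof}
The complement of $Z$ is covered by the open sets $G$ and $\{r>\sigma\}$, and $u$ vanishes on the latter. So we may work in $G$. Set $f\doteqdot\log(d/\sigma)$. We claim that
\begin{equation}\label{eq:f}
\Box f\ge\tfrac23|\cd f|^2\;\;\text{a.e.}\quad\text{and}\quad\pd_Nf\ge0\;\;\text{on}\;\;\pd M\,,
\end{equation}
where the second inequality refers to all limits of gradients. For constant $\sigma$, this follows from (L2), (L3) and convexity. In the second case, $\Box\log\sigma=-3\alpha$ and $|\cd\log\sigma|\le2\alpha R_0$. So (L2) gives
\[
\Box f\ge\tfrac34|\cd\log d|^2+3\alpha\ge\tfrac23|\cd f|^2-24\alpha^2R_0^2+3\alpha\ge\tfrac23|\cd f|^2\,,
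\]
while (L3) gives $\pd_Nf\ge c_0-2\alpha R_0\ge0$.

By \eqref{eq:f}, the function $v\doteqdot2\mathrm e^{f/2}$ satisfies $\Box v\ge|\cd v|^2/3v$ almost everywhere. Hence $u=(1-v)_+$ is semiconvex and satisfies $\Box u\le-\frac13|\cd u|^2$ almost everywhere. The singular part of the Laplacian of a semiconvex function is nonnegative, so the claim holds when $\zeta$ vanishes on $\pd M$.

In general, test with $\zeta\min\{b/\delta,1\}$, where $b$ is the distance to the barrier. The additional term on the left is $\delta^{-1}\int_{\{b<\delta\}}\zeta\,\cd b\cdot\cd u$. Since $\cd b=-N$ and $\pd_Nu\le0$ on $\pd M$, its lower limit as $\delta\to0$ is nonnegative.
\end{proof}

\section{Cutting out the necks}

We next show that the points which have small density scale but are not layered can be cut out at negligible cost.

\begin{proposition}\label{prop:cutoff}
Let $\{M^j_t\}$ be rescalings, defined on a bounded open interval $I'$, and let $I\subset I'$ be a compact interval. Suppose that there are vector fields $S_j$ such that, for each $R$,
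\[
|H|\le|S_j|+C_R\;\;\text{in}\;\;B_R\times I'\quad\text{and}\quad\int_{I'}\int_{B_R}|S_j|^2d\mu^j_t\,dt\to0\,.
\]
Let $\sigma_j\to0$ be positive numbers and fix $R$. Then there are Lipschitz functions $\chi_j:\R^3\times I\to[0,1]$, vanishing near every point of the flow in $\overline B_R\times I$ which is not layered and has $r\le\sigma_j$, such that
\[
\int_I\int\big(|D\chi_j|^2+|\pd_t\chi_j|+1-\chi_j\big)d\mu^j_t\,dt\to0\,.
\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:GB}, $\int_{I'}\int_{B_{2R}}|A|^2\le C_1$ for some $C_1$ independent of $j$. Let $\epsilon$ be as in Proposition \ref{prop:dichotomy}, fix a large $K$, and let $\eta$ be the corresponding constant. For large $j$, each point $z$ to be cut out satisfies (a) or (b), and its cylinders lie in $B_{2R}\times I'$.

The cylinders $P(z)$ are balls of radius $r(z)$ in one metric on $\R^3\times\R$, and the cylinders $Q(z)$ are balls of radius $r(z)$ in another. We apply the Vitali covering lemma to each family separately. The resulting disjoint subfamilies are finite, since $r$ is bounded below for fixed $j$.

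\emph{Points satisfying} (a). By (A),
\[
\iint_{P(z)}|H|^2\le2\iint_{P(z)}|S_j|^2+CC_{2R}^2K^4r^4\,.
\]
Since $r\le\sigma_j\to0$, it follows that $\iint_{P(z)}|S_j|^2\ge\eta r^2/4$ for large $j$. Choose disjoint cylinders $P_i$, with radii $r_i$, whose fivefold enlargements cover these points. Then $\sum r_i^2\to0$ as $j\to\infty$. Let $\chi^i$ vanish on $5P_i$ and equal one outside $10P_i$, with $|D\chi^i|^2+|\pd_t\chi^i|\le C(Kr_i)^{-2}$. By (A),
\[
\sum_i\iint\big(|D\chi^i|^2+|\pd_t\chi^i|\big)\le CK^2\sum_ir_i^2\to0\,.
\]

\emph{Points satisfying} (b). Choose disjoint cylinders $Q_i$, with centres $(X_i,t_i)$ and radii $r_i$, whose fivefold enlargements cover these points. By (b),
\[
\sum_iK^2r_i^2\le C_1/\epsilon\,.
\]
Set $\chi^i\doteqdot1-\vartheta(t)\varphi(|X-X_i|)$, with $\vartheta$ and $\varphi$ as follows. The function $\vartheta$ equals one for $|t-t_i|\le25K^2r_i^2$ and decreases linearly to zero at $|t-t_i|=50K^2r_i^2$. The function $\varphi(s)$ equals one for $s\le5r_i/\epsilon$ and decreases linearly in $\log s$ to zero at $s=5\sqrt K\,r_i/\epsilon$. Applying (A) on dyadic annuli,
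\[
\int|D\varphi|^2d\mu^j_t\le\frac{C}{\log K}\quad\text{and}\quad\int\varphi\,d\mu_t^j\le\frac{CKr_i^2}{\epsilon^2}\,.
\]
Therefore
\[
\sum_i\iint\big(|D\chi^i|^2+|\pd_t\chi^i|\big)\le\frac{CC_1}{\epsilon}\left(\frac1{\log K}+\frac1{\epsilon^2K}\right).
\]

Let $\chi_j$ be the minimum of all the functions $\chi^i$. Its derivatives agree almost everywhere with those of one of the $\chi^i$, so the estimates add. In addition, $\iint(1-\chi_j)\le C_K\sum r_i^4\le C_K\sigma_j^2\sum r_i^2\to0$. The claim follows upon letting $K\to\infty$ sufficiently slowly with $j$.
\end{proof}

\section{Persistence of the separation}

Set $L\doteqdot\mathrm e^{150}$ and $a_0\doteqdot a_1/17$. Given a centre $(Y,t_0)$, define the scale invariant quantity
\[
\mathcal E(s,\sigma)\doteqdot\gamma_{t_0-s^2}\big(\{r\le\sigma s\}\big)\,.
\]

\begin{proposition}\label{prop:persistence}
For each $a\in(0,a_0]$ there exists $\delta>0$ with the following property. Consider a rescaling which is defined on $[t_0-2s^2,t_0)$, a centre $(Y,t_0)$, and numbers $s,\sigma\in(0,\delta]$. If
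\[
\mathcal D\big(t_0-2s^2,\,t_0-\tfrac{s^2}{2L^2}\big)\le\delta\quad\text{and}\quad\mathcal E(s,\sigma)\le a\,,
\]
then $\mathcal E(s',\sigma)\le a$ for some $s'\in[s/L,s/\sqrt L]$.
\end{proposition}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $\delta_j\to0$. Rescale so that the centre is the spacetime origin and $s=1$. Set $I\doteqdot[-1,-L^{-2}]$ and $I'\doteqdot(-2,-\frac12L^{-2})$. Let $u$ and $Z$ correspond to the constant threshold $\sigma=\sigma_j\to0$. We suppress the index $j$.

Proposition \ref{prop:cutoff} applies with $S_j=S$. Multiply the resulting functions by a radial cut-off supported in $B_R$, and let $R\to\infty$ slowly with $j$. By (A) and the decay of $\rho$, we obtain functions $\chi$ which vanish near $Z$ and satisfy
\begin{equation}\label{eq:cost}
\int_I\int\big(|D\chi|^2+|\pd_t\chi|+1-\chi\big)d\gamma_t\,dt\to0\,.
\end{equation}

Apply \eqref{eq:Huisken} with $U=\chi^2u$ and Lemma \ref{lem:subsolution} with $\zeta=\chi^2\rho$. Since $0\le u\le1$ and $2\chi|\cd\chi||\cd u|\le\frac16\chi^2|\cd u|^2+6|D\chi|^2$, we find that
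\begin{multline*}
\frac d{dt}\int\chi^2u\,d\gamma_t+\frac16\int\chi^2|\cd u|^2d\gamma_t\\
\le\beta+\int\Big(6|D\chi|^2+2|\pd_t\chi|+2|D\chi|\big(|H|+|D\log\rho|\big)\Big)d\gamma_t\,.
\end{multline*}
The integral $\int_I\int(|H|^2+|D\log\rho|^2)\,d\gamma_t\,dt$ is bounded. So the integral of the right hand side over $I$ tends to zero, by \eqref{eq:cost} and the Cauchy--Schwarz inequality. At time $-1$, we have $\int\chi^2u\,d\gamma\le a$ by \eqref{eq:u values}. Thus $w\doteqdot\chi u$ satisfies
\begin{equation}\label{eq:energy}
\sup_{t\in I}\int w^2d\gamma_t\le a+o(1)\quad\text{and}\quad\int_I\int|\cd w|^2d\gamma_t\,dt\le12a+o(1)\,.
\end{equation}

We now average over $[-L^{-1},-L^{-2}]$ with respect to the measure $dt/|t|$, whose total mass there is $\log L=150$. For large $j$, this yields a time $t'$ in that interval at which
\begin{equation}\label{eq:good time}
|t'|\int\big(|\cd w|^2+|S|^2\big)d\gamma_{t'}+\int(1-\chi)\,d\gamma_{t'}\le\frac{13a}{150}\,.
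\end{equation}
By \eqref{eq:energy}, $\gamma_{t'}(\{w>\frac14\})\le17a\le a_1$. So Lemma \ref{lem:Poincare} applies to $v\doteqdot(w-\frac14)_+$, and bounds $\int v^2d\gamma_{t'}$ by the first term in \eqref{eq:good time}.

Consider a point at which $r\le\sigma/128$. If $\chi>\frac34$ there, then the point is layered, so \eqref{eq:u values} gives $w\ge\frac9{16}$ and hence $v\ge\frac5{16}$. Consequently
\[
\gamma_{t'}\big(\{r\le\sigma/128\}\big)\le11\int\big(v^2+1-\chi\big)d\gamma_{t'}\le\tfrac{143}{150}a\,.
\]
Since $s'\doteqdot\sqrt{|t'|}\le L^{-1/2}\le\frac1{128}$, we conclude that $\mathcal E(s',\sigma)\le a$. This is a contradiction.
\end{proof}

The argument loses a fixed factor in the threshold, which is made up for by the passage to a smaller scale. Over long times, it is instead made up for by the curvature of the barrier.

\begin{proposition}\label{prop:persistence long}
Suppose that $T=\infty$ and that $\pd\Omega$ has positive curvature. There exists $L_1$ such that, for each $a\in(0,a_0]$, there exists $\delta>0$ with the following property. If $t\ge\delta^{-1}$, $\sigma_0\in(0,\delta]$ and $\mu_t(\{r\le\sigma_0\})\le a$, then $\mu_{t'}(\{r\le\sigma_0\})\le a$ for some $t'\in[t+L_1,t+2L_1]$.
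\end{proposition}
\begin{proof}
Choose $L_1\ge150$ so that $\mathrm e^{\alpha(L_1-R_0^2)}\ge128$. Take a sequence of counterexamples with $\delta_j\to0$, and translate time so that $t=0$. Set $I\doteqdot[0,2L_1]$ and $I'\doteqdot(-1,2L_1+1)$. Since $\int_0^\infty\int|H|^2$ is bounded by the initial area, $\int_{I'}\int|H|^2\to0$.

Let $u$ and $Z$ correspond to the threshold
\[
\sigma\doteqdot\sigma_0\,\mathrm e^{\alpha(|X|^2+t-R_0^2)}\,.
\]
It is at most $\sigma_0$ at time $0$, is at least $128\sigma_0$ for $t\ge L_1$, and tends to zero uniformly on $I$ along the sequence. Proposition \ref{prop:cutoff}, with $S_j=H$, provides cut-off functions which vanish near $Z$ and satisfy \eqref{eq:cost} in the unweighted case. We obtain \eqref{eq:energy} exactly as before.

Averaging over $[L_1,2L_1]$ yields a time $t'$ at which \eqref{eq:good time} holds, with the factor $|t'|$ replaced by $1$. The unweighted case of Lemma \ref{lem:Poincare} then gives $\mu_{t'}(\{r\le\sigma/128\})\le a$. This set contains $\{r\le\sigma_0\}$, which is a contradiction.
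\end{proof}

\section{Multiplicity one}

\subsection{The density of the limit}

We first relate the density scale to multiplicity.

\begin{lemma}\label{lem:density}
Suppose that timeslices of a sequence of rescalings have area measures $\mu^j\to\mu$, and that positive continuous weights $\rho_j$ converge locally uniformly to $\rho$. Let $F$ be the set on which $\tilde\mu$ has density at least two. Then, for every $\sigma>0$,
\[
\int_F\rho\,d\mu\le\liminf_{j\to\infty}\int_{\{r\le\sigma\}}\rho_j\,d\mu^j\,.
\]
\end{lemma}
\begin{proof}
Each $Y\in F$ admits $s<\min\{\sigma,s_*\}$ with $\tilde\mu(B_s(Y))>\frac74\pi s^2$. For large $j$, balls of slightly larger radius centred near $Y$ then have area ratio at least $\frac32$. So each compact subset of $F$ has a neighbourhood in which $r\le\sigma$ for all large $j$. The claim follows from the lower semicontinuity of mass on open sets.
\end{proof}

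By a \emph{model limit} we mean either a tangent flow at a point $(Y,T)$ with $T<\infty$, restricted to $t<0$, or, if $T=\infty$, a limit of the flows $\{M_{t_j+t}\}$ with $t_j\to\infty$. A model limit $\{\mu^\infty_t\}$ is self-similar in the first case, and static in the second since $\int_0^\infty\int|H|^2<\infty$. In both cases, $\iint|H|^2$ is locally bounded along the approximating sequence $\{M^j_t\}$. By Lemma \ref{lem:GB}, so is $\iint|A|^2$.

\begin{lemma}\label{lem:planes}
At every point of the support of a model limit, every tangent flow doubles to a static plane. Its multiplicity is the density $\Theta$ of $\tilde\mu_t^\infty$ at that point, which is therefore a positive integer.
\end{lemma}
\begin{proof}
The slices of a model limit differ by dilations which depend smoothly on time. So each of its tangent flows is static. Being also self-similar, it is a tangent cone of the slice. Since all slices are similar, it suffices to study the tangent cones of one slice.

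By Fatou's lemma, we may choose a time $t$ such that, near any given point $Y$, the measures $|A|^2\mu^j_t$ converge along a subsequence to a finite measure $\omega$. Now $\omega(B_s(Y)\setminus\{Y\})\to0$ as $s\to0$. By a diagonal argument, the double of any tangent cone at $Y$ is a limit of dilates of the surfaces $\widetilde M^j_t$ along which $\int|A|^2\to0$ on compact subsets of $\R^3\setminus\{0\}$. By (D), the doubled cone is embedded and totally geodesic away from its vertex. So it is a plane with integer multiplicity.
\end{proof}

\begin{proposition}\label{prop:everywhere}
If a model limit satisfies $\Theta=1$ almost everywhere on each slice, then it is smooth and properly embedded, and the convergence is locally smooth with multiplicity one.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:planes} and (C), it suffices to rule out a point $(Y,t_0)$ with $\Theta\ge2$. Given such a point, choose centres $(Y_j,t_0)$ for the approximating flows, with $Y_j\to Y$. We take $Y_j$ on the barrier if $Y$ lies on the limiting barrier, and $Y_j=Y$ otherwise. Lemma \ref{lem:dissipation} then applies with $\Lambda$ independent of $j$. Let $\delta$ correspond to $a=a_0$ in Proposition \ref{prop:persistence}.

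The weighted area of the limit flow about $(Y,t_0)$ converges as $t\nearrow t_0$. So, by Lemma \ref{lem:dissipation}, there is $s_0\in(0,\delta]$ such that, for each $s_1\in(0,s_0)$,
\[
\mathcal D_j\big(t_0-2s_0^2,\,t_0-\tfrac{s_1^2}{2L^2}\big)\le\delta\quad\text{for all large}\;j\,.
\]
By hypothesis and (C), the convergence at time $t_0-s_0^2$ is smooth with multiplicity one on an open set of full measure. Near compact subsets of this set, $r$ is bounded below independently of $j$. Together with (A), this gives $\sigma\in(0,\delta]$ such that $\mathcal E_j(s_0,\sigma)\le a_0$ for all large $j$. Iterating Proposition \ref{prop:persistence}, we find for each $s_1$ and all large $j$ a scale $s\in[s_1,Ls_1]$ with $\mathcal E_j(s,\sigma)\le a_0$.

Let $s_1\to0$ sufficiently slowly as $j\to\infty$. The slices at time $t_0-s^2$, dilated by $s^{-1}$ about $Y_j$, then subconverge to a tangent cone of the limit at $(Y,t_0)$. Its double has density $\Theta\ge2$ everywhere, and its weighted area is at least $\Theta/2\ge1$. Lemma \ref{lem:density} now gives $1\le a_0$, which is false.
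\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Take the centre $(Y,T)$ and fix $a\in(0,a_0]$. Let $\delta$ be given by Proposition \ref{prop:persistence}. By Lemma \ref{lem:dissipation}, there is $s_0\in(0,\delta]$ with $\mathcal D(T-2s_0^2,T)\le\delta$. Since $r$ is bounded below at time $T-s_0^2$, there is $\sigma\in(0,\delta]$ with $\mathcal E(s_0,\sigma)=0$. Proposition \ref{prop:persistence} then yields scales $s_k\to0$ such that
\[
s_k/L\le s_{k+1}\le s_k/\sqrt L\quad\text{and}\quad\mathcal E(s_k,\sigma)\le a\quad\text{for all}\;k\,.
\]
Consider a tangent flow obtained from the sequence $\lambda_j$. For each large $j$, some $s_k$ lies in $[\lambda_j,L\lambda_j]$. By Lemma \ref{lem:density}, the set $\{\Theta\ge2\}$ has weighted area at most $a$ at some time in $[-L^2,-1]$. By self-similarity, the same is true at every negative time. Since $a$ was arbitrary, $\Theta=1$ almost everywhere. The theorem follows from Proposition \ref{prop:everywhere}.
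\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Fix $a\in(0,a_0]$. In the same way, Proposition \ref{prop:persistence long} yields $\sigma_0>0$ and a sequence of times tending to infinity, with gaps of length at most $2L_1$, at which $\mu_t(\{r\le\sigma_0\})\le a$. Any limit of the flows $\{M_{t_j+t}\}$ is static, so Lemma \ref{lem:density} shows that $\{\Theta\ge2\}$ has area at most $a$. Thus $\Theta=1$ almost everywhere, and Proposition \ref{prop:everywhere} applies. A smooth static solution is a free boundary minimal surface.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:discs}]
Let $\Sigma$ be given by Theorem \ref{thm:finite} at a singular point, and let $\widetilde\Sigma$ be its double. This is a smooth, properly embedded self-shrinker in $\R^3$. It is a $C^1$ limit, with multiplicity one, of open subsets of the abstract double of $M$, which is a sphere. So any two loops in $\widetilde\Sigma$ have even intersection number. By Brendle's theorem \cite{Brendle}, a properly embedded self-shrinker with this property is a plane, a round cylinder or a round sphere.

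By (C), $\widetilde\Sigma$ is neither empty nor a plane. A sphere cannot occur at an interior point, since $M$ has no closed component. At a boundary point, $\widetilde\Sigma$ is symmetric across the boundary plane, which leaves the cases listed.

The limits in Theorem \ref{thm:infinite} are diffeomorphic to $M$. In the ball, a free boundary minimal disc is equatorial by a theorem of Nitsche \cite{Nitsche}, and an embedded free boundary minimal annulus is a critical catenoid by a theorem of Parise and Zhu \cite{PZ}.
\end{proof}

\end{document}
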